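\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.82]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ini}{\mathrm{ini}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\underline{\emph{#1}}:}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
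\newtheorem{result}[theorem]{Main result}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{The hysteretic limit of lattice and viscous forward-backward\\ diffusion with general bistable nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive a Stefan problem with hysteresis from the lattice and the viscous regularization of a forward-backward diffusion equation. For smooth bistable laws such as the cubic, we prove in every space dimension that no limit charges the spinodal interval if the initial data do not, and that every limit obeys the hysteretic flow rule. The initial phases may be distributed arbitrarily. For the one-dimensional lattice with finitely many interfaces we obtain the flow rule for all Lipschitz bistable laws, and in the trilinear case the entire family converges. The main step is a flatness estimate which allows us to trace phase mixtures backward in time.
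\end{abstract}

{\small
\noindent Keywords: \emph{ill-posed diffusion equations, hysteresis, sharp-interface limit, Young measures}\\
MSC (2020): 34A33, 35K70, 35R25, 35R35, 74N30}

{\scriptsize\tableofcontents}

%------------------------------------------------------------------
\section{Introduction}
%------------------------------------------------------------------

A basic model for diffusive phase transitions is the equation
\begin{equation}\label{eq:PDE}
\partial_tU=\Delta P,\qquad P=\phi(U),\qquad t\ge0,\quad x\in\R^d,
\end{equation}
where $\phi$ is the derivative of a double-well potential. Thus $\phi$ has two increasing branches, the \emph{phases}, and decreases on a \emph{spinodal interval} $(a,b)$ from a local maximum $p^*$ to a local minimum $p_*$. The decreasing branch makes \eqref{eq:PDE} ill-posed, and a microscopic model with small length $\eps$ is needed to select solutions. We study the lattice
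\begin{equation}\label{eq:lattice}
\eps^2\dot u_j=\sum_{|i-j|=1}\big(\phi(u_i)-\phi(u_j)\big),\qquad j\in\Z^d,
\end{equation}
which we have written in the macroscopic time, and the viscous regularization
\begin{equation}\label{eq:viscous}
\partial_tu_\eps=\Delta\phi(u_\eps)+\eps^2\Delta\partial_tu_\eps .
\end{equation}
For \eqref{eq:lattice} we set $u_\eps(t,x):=u_j(t)$ on the cell $\eps(j+[0,1)^d)$, and in both cases we write $p_\eps:=\phi(u_\eps)$.

The analysis of Plotnikov \cite{Plo94} and of Evans and Portilheiro \cite{EP04} predicts a free boundary problem for $\eps\to0$, \emph{provided} that the limit stays in the two phases. For $d=1$, an interface $x=\Xi(t)$ should then satisfy the Stefan condition
\begin{equation}\label{eq:Stefan}
\dot\Xi\,\jump{U}+\jump{\partial_xP}=0,\qquad \jump{P}=0,
\end{equation}
and the hysteretic flow rule
\begin{equation}\label{eq:flow}
P=p^*\quad\text{if }\ \dot\Xi\,\jump{U}<0,\qquad\qquad P=p_*\quad\text{if }\ \dot\Xi\,\jump{U}>0 .
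\end{equation}

For the lattice with moving interfaces, this has been proven by Helmers and Herrmann, first for a bilinear law \cite{HH13} and then for a trilinear one \cite{HH18}. Both results concern $d=1$ and well-prepared data with a single interface that can move in one direction only. Their proofs superpose the fluctuations created by the individual phase transitions and therefore need piecewise linearity. Genuinely nonlinear laws and irregular phase distributions are named in \cite{HH18} as open problems. Nonlinear laws are admitted in \cite{GN11,BGN13}, but there the interfaces stand still.

For the viscous model, well-posedness and a family of entropy inequalities go back to \cite{NCP91,Plo94}. Under a nondegeneracy condition on $\phi$, Plotnikov showed that each limit is a superposition of \emph{three} Dirac measures, one of which lies on the unstable branch. His method has been developed further in \cite{PS20,Skr21}. In particular, Skrzeczkowski \cite{Skr21} obtains such a representation under the hypothesis that the unstable branch is not charged. Two-phase solutions are studied in \cite{MTT09,Sma10,ST13}, a formulation with hysteresis operators in \cite{Vis02}, traveling waves in \cite{GHJ23}, and a time-discrete scheme for the bilinear limit problem in \cite{HJ24}. The last two papers describe the justification of \eqref{eq:Stefan}--\eqref{eq:flow} from \eqref{eq:viscous} as open, and we know of no later solution.

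In this paper we show that the unstable branch is never charged and derive the flow rule for both models. We work in the following setting.

\begin{assumption}[Bistable law]\label{ass:phi}
The function $\phi$ is locally Lipschitz, strictly increasing on $(-\infty,a]$ and on $[b,\infty)$, and strictly decreasing on $[a,b]$. There are $a_0<a<b<b_0$ with
\[
\phi(a_0)=\phi(b)=p_*,\qquad \phi(a)=\phi(b_0)=p^* .
\]
\end{assumption}

We fix a compact interval $I$ whose interior contains $[a_0,b_0]$. We call $\phi$ \emph{rounded} if there are $m>1$ and $c>0$ such that $\phi'\ge c$ a.e.\ on $I\setminus[a_0+c,b_0-c]$ and
\begin{equation}\label{eq:rounded}
c\,|u-v|^m\le|\phi(u)-\phi(v)|\le c^{-1}|u-v|^m\qquad\text{for } v\in\{a,b\},\quad |u-v|\le c .
\end{equation}
This holds with $m=2$ for $\phi(u)=u^3-u$, and for every bistable $C^2$ law whose only critical points are two nondegenerate extrema.

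\subsection{Overview of the key mechanisms}

We do not resolve the microscopic fluctuations but study an arbitrary Young measure limit. The central objects are the \emph{excess functions}
\begin{equation}\label{eq:excess}
z^+:=(P-p^*)_+,\qquad z^-:=(p_*-P)_+ .
\end{equation}
Let us say informally that $z^\pm$ is \emph{flat} on a cube of side $\rho$ if it is smaller there than a high power of $\rho$. For rounded laws, three mechanisms interact.
\begin{enumerate}
\item There are entropies which approximate the indicator function of $\{u>a\}$ and have a very small flux as long as $z^+$ is flat. On such cubes no material leaves the $-$-phase. Likewise, no material leaves the $+$-phase where $z^-$ is flat.
\item The function $z^+$ satisfies a Caccioppoli inequality and vanishes outside the pure $+$-phase. It is therefore flat on nearly all cubes that keep a fixed portion of other material for some time. The exceptional cubes have polynomially small total volume. The same holds for $z^-$.
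\item At almost every position, at every time and on every small scale, at least one of $z^+$ and $z^-$ is flat.
\end{enumerate}
Suppose now that some cubes are in neither pure phase at a given time. By the third statement we may assume that $z^-$ is flat. By the first, these cubes were not in the pure $+$-phase shortly before. By the second, $z^+$ is flat on most of them, so they were not in the pure $-$-phase either. The losses in this step are so small that it can be repeated until we are arbitrarily close to $t=0$. Hence every mixture, and in particular all spinodal mass, must have been present initially.

\subsection{Main result and plan of the paper}

Let $\beta_-$ and $\beta_+$ be the inverses of $\phi$ on $(-\infty,a]$ and $[b,\infty)$, extended by constants beyond $p^*$ and $p_*$, respectively. A \emph{state} is a pair $(p,\la)\in\phi(I)\times[0,1]$ with $\la=1$ if $p>p^*$ and $\la=0$ if $p<p_*$. It represents the probability measure
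\[
\nu[p,\la]:=(1-\la)\,\delta_{\beta_-(p)}+\la\,\delta_{\beta_+(p)} .
\]
A state is \emph{strict} if this measure charges neither $a$ nor $b$.

\begin{assumption}[Initial data]\label{ass:data}
The functions $u_\eps(0,\cdot)$ take values in $I$ and generate, as $\eps\to0$, a Young measure $\nu_{0,x}=\nu[P_\ini(x),\la_\ini(x)]$ with a measurable field of states $(P_\ini,\la_\ini)$.
\end{assumption}

Examples are data that converge in $L^1_\loc$ to a function with values outside $(a,b)$. The phases may also oscillate in any pattern with limiting volume fraction $\la_\ini$, as long as $p_\eps(0,\cdot)$ converges in $L^1_\loc$.

An \emph{entropy pair} $(\eta,G)$ consists of a convex $G:\R\to\R$ and a Lipschitz function $\eta$ on $I$ with $\eta'=G'\circ\phi$ a.e.

\begin{definition}[Hysteretic solution]\label{def:sol}
Let $(P,\la)$ be a measurable field of states with $\nabla P\in L^2_\loc([0,\infty)\times\R^d)$, and set $\nu:=\nu[P,\la]$ and $U:=(1-\la)\beta_-(P)+\la\beta_+(P)$. We call $(P,\la)$ a hysteretic solution if the following conditions hold.
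\begin{enumerate}
\item \emph{(Stefan problem)} $\partial_tU=\Delta P$ in the sense of distributions.
\item \emph{(entropy inequalities)} For every entropy pair with smooth $G$ we have
\begin{equation}\label{eq:entropy}
\partial_t\av{\nu,\eta}+G''(P)|\nabla P|^2\le\Delta G(P).
\end{equation}
\item \emph{(flow rule)} For a.e.\ $x$, the function $\la(\cdot,x)$ is essentially nonincreasing on every time interval on which $P(\cdot,x)\le p^*$ a.e., and essentially nondecreasing on every time interval on which $P(\cdot,x)\ge p_*$ a.e.
\item \emph{(initial condition)} $\nu_t\to\nu_0$ as Young measures when $t\to0$ outside a null set.
\end{enumerate}
\end{definition}

The third condition is the law of a delayed relay. For $d=1$, continuous $P$ and pure phases separated by a smooth curve, it implies \eqref{eq:flow}, and the first condition is the weak form of \eqref{eq:PDE} and \eqref{eq:Stefan}.

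\begin{result}[Convergence to hysteretic solutions]\label{res:main}
Let Assumptions \ref{ass:phi} and \ref{ass:data} hold, and consider one of the following cases.
\begin{enumerate}
\item[(A)] The law $\phi$ is rounded, $d\ge1$ is arbitrary, $u_\eps$ solves \eqref{eq:lattice} or \eqref{eq:viscous}, and $(P_\ini,\la_\ini)$ is strict a.e.
\item[(B)] The law $\phi$ is arbitrary, $d=1$, and $u_\eps$ solves \eqref{eq:lattice}. At $t=0$, all but at most $S_0$ bonds $\{j,j+1\}$ have both ends in $(-\infty,a]$ or both ends in $[b,\infty)$, where $S_0$ does not depend on $\eps$.
\end{enumerate}
Then every sequence $\eps\to0$ has a subsequence along which $u_\eps$ generates the Young measure $\nu[P,\la]$ of a hysteretic solution. In particular, $p_\eps\to P$ in $L^q_\loc([0,\infty)\times\R^d)$ for all $q<\infty$. Moreover:
\begin{enumerate}
\item In case (A), the state $(P,\la)$ is strict and $\la(t,x)\in\{0,1,\la_\ini(x)\}$ a.e. If $\la_\ini\in\{0,1\}$ a.e., then $u_\eps\to U$ in $L^q_\loc$, and $U$ is a weak solution of \eqref{eq:PDE} with $U\notin[a,b]$ a.e.
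\item In case (B), we have $u_\eps\to U$ in $L^q_\loc$ and $\la\in\{0,1\}$, and $\la(t,\cdot)$ has at most $S_0$ jumps.
\item Suppose in case (B) that $\phi(u)=u+1$ for $u\le a$ and $\phi(u)=u-1$ for $u\ge b$. Then the entire family converges, and the limit is the only hysteretic solution with $\la\in\{0,1\}$ and a bounded number of jumps.
\end{enumerate}
\end{result}

The setting of \cite{HH18} is the special case of the last statement with a linear spinodal branch, $S_0=1$ and well-prepared data. Here the data may be rough, and there may be several interfaces, which can reverse their direction and collide. Some condition on the initial spinodal mass is necessary since constants in $(a,b)$ are stationary for both models.

The result has three limitations. For general $\phi$ we do not prove uniqueness for the limit problem, so the convergence is along subsequences. Laws with corners are covered only in case (B). Finally, we make no claim about the regularity of the interfaces or the continuity of $P$, both of which are established in \cite{HH18} for the data considered there.

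In \S\ref{sec:micro} we collect the entropy relations and show that the one-dimensional lattice creates no interfaces. The core of the paper is \S\ref{sec:spinodal}, where the three mechanisms are made precise. In \S\ref{sec:limit} we prove compactness (Propositions \ref{pro:compA} and \ref{pro:compB}), identify the limit (Theorem \ref{thm:limit}), and show uniqueness (Theorem \ref{thm:unique}). These four statements together give Main result \ref{res:main}.

%------------------------------------------------------------------
\section{Properties of the regularized dynamics}\label{sec:micro}
%------------------------------------------------------------------

This section does not use \eqref{eq:rounded}. The entropy balance and the commutation relation below are due to \cite{NCP91,Plo94} in the viscous case, and the entropy inequalities for the lattice appear in \cite{HH18}. We give proofs that cover both models.

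\subsection{Existence and entropy balance}

Both \eqref{eq:lattice} and \eqref{eq:viscous} can be written as
\begin{equation}\label{eq:nonlocal}
\partial_tu_\eps=\cL_\eps p_\eps,\qquad
\cL_\eps f:=\frac1\eps\int\nabla_\eps f\dd J(y),\qquad
\nabla_\eps f(x,y):=\frac{f(x+\eps y)-f(x)}{\eps}.
\end{equation}
For the lattice, $J=\sum_i(\delta_{e_i}+\delta_{-e_i})$. For the viscous model, $J$ is the kernel of $(1-\Delta)^{-1}$, which is positive, radially decreasing and exponentially decaying. In both cases $J$ is finite and even with $\int y_iy_k\dd J=2\delta_{ik}$. Hence $\cL_\eps$ is symmetric and $\cL_\eps\psi\to\Delta\psi$ in $L^1$ for $\psi\in C_c^\infty$.

\begin{lemma}[Entropy balance and energy bound]\label{lem:balance}
Equation \eqref{eq:nonlocal} has a unique solution in $C^1([0,\infty);L^\infty)$, and this solution takes values in $I$. Every entropy pair with $G\in C^1$ satisfies
\begin{equation}\label{eq:balance}
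\partial_t\eta(u_\eps)+\cD^G_\eps=\cL_\eps G(p_\eps),\qquad
\cD^G_\eps:=\frac1{\eps^2}\int\big(G(\hat p_\eps)-G(p_\eps)-G'(p_\eps)(\hat p_\eps-p_\eps)\big)\dd J\ge0,
\end{equation}
where $\hat p_\eps:=p_\eps(t,x+\eps y)$. For compact $K\subset[0,\infty)\times\R^d$ and $\eps,|h|\le1$ we have
\begin{equation}\label{eq:energy}
\int_K\int|\nabla_\eps p_\eps|^2\dd J\le C_K,\qquad
\|p_\eps(\cdot,\cdot+h)-p_\eps\|_{L^2(K)}\le C_K(|h|+\eps).
\end{equation}
\end{lemma}

\begin{proof}
Extend $\phi|_I$ by constants. Then \eqref{eq:nonlocal} is a globally Lipschitz ODE in $L^\infty$. Since $\phi|_I$ is maximal at $\max I$ and minimal at $\min I$, we have $\partial_tu_\eps\le0$ where $u_\eps\ge\max I$ and $\partial_tu_\eps\ge0$ where $u_\eps\le\min I$. Thus $I$ is invariant. Multiplication by $G'(p_\eps)$ gives \eqref{eq:balance}. Testing this identity for $G(p)=p^2$ with a cutoff function yields the first bound in \eqref{eq:energy}.

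By the triangle inequality it suffices to prove the second bound for $|h|\le\eps$. On the lattice, the increment is then a sum of at most $d$ nearest-neighbor differences. In the viscous case we write $h=h'+(h-h')$, average over $|h'|\le\eps$, and use that $J$ is bounded below on $\{|y|\le2\}$.
\end{proof}

We also note the following fact, which is verified by moving $\nabla_\eps$ onto a test function. If $f_\eps\rightharpoonup f$ weakly-$*$ in $L^\infty$ and $\nabla_\eps f_\eps$ obeys the first bound in \eqref{eq:energy}, then $\nabla f\in L^2_\loc$ and
\begin{equation}\label{eq:weakgrad}
\nabla_\eps f_\eps\rightharpoonup y\cdot\nabla f\quad\text{in }L^2_\loc\big(\mathrm{d}t\dd x;L^2(J)\big),\qquad\text{where}\quad \tfrac12\int|y\cdot\nabla f|^2\dd J=|\nabla f|^2 .
\end{equation}

\subsection{Young measure limits}

From now on we fix a subsequence along which $u_\eps$ generates a Young measure $\nu_{t,x}$. We write $\av f:=\av{\nu_{t,x},f}$, set $U:=\av{\mathrm{id}}$ and $P:=\av\phi$, and define $z^\pm$ by \eqref{eq:excess}. By \eqref{eq:weakgrad} we have $\nabla P\in L^2_\loc([0,\infty)\times\R^d)$.

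Let $\cT\subset(0,\infty)$ be the set of common Lebesgue points of the functions $t\mapsto\int\av f\psi\dd x$ with $f\in C(I)$ and $\psi\in L^1(\R^d)$. By separability it has full measure. We tacitly remove further null sets from $\cT$, so that statements valid for a.e.\ $(t,x)$ hold for every $t\in\cT$ and a.e.\ $x$.

\begin{proposition}[Entropy relations in the limit]\label{pro:young}
The following statements hold.
\begin{enumerate}
\item For all entropy pairs, all $s<t$ in $\cT\cup\{0\}$ and all $0\le\psi\in C_c^\infty(\R^d)$ we have
\begin{equation}\label{eq:mv}
\int\big(\av\eta(t)-\av\eta(s)\big)\psi\dd x\le\int_s^t\!\!\int\av{G\circ\phi}\,\Delta\psi\dd x\dd t' .
\end{equation}
In particular, $\partial_tU=\Delta P$.
\item For a.e.\ $(t,x)$, all entropies $\eta$ and all continuous $g$ we have
\begin{equation}\label{eq:commute}
\av{\eta\cdot(g\circ\phi)}=\av\eta\,\av{g\circ\phi}.
\end{equation}
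\item For a.e.\ $(t,x)$, the measure $\nu_{t,x}$ is carried by $[a_0,b_0]$ or is a Dirac measure. Consequently, $(p_\eps-p^*)_+\to z^+$ and $(p_*-p_\eps)_+\to z^-$ in $L^2_\loc$. Moreover, $\nu=\delta_U$ with $U>b_0$ where $z^+>0$, and $\nu=\delta_U$ with $U<a_0$ where $z^->0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The level sets of $\phi$ are finite, so mollifying $G$ approximates both $G$ and $\eta$ uniformly. We may therefore assume that $G$ and $g$ are smooth, and by separability the null sets can be chosen independently of them. Inequality \eqref{eq:mv} is the weak limit of \eqref{eq:balance}, and $G(p)=\pm p$ gives the equation.

Let $\omega_r$ be an even spatial mollifier of radius $r$. By \eqref{eq:balance} and \eqref{eq:energy}, the functions $\eta(u_\eps)*\omega_r$ are bounded in $W^{1,1}_\loc$ with respect to $(t,x)$ for fixed $r$. They thus converge strongly to $\av\eta*\omega_r$. For a test function $\zeta$, the translation estimate in \eqref{eq:energy} gives
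\[
\iint\eta(u_\eps)\,g(p_\eps)\,\zeta=\iint\big(\eta(u_\eps)*\omega_r\big)\,g(p_\eps)\,\zeta+O(r+\eps).
\]
Letting $\eps\to0$ and then $r\to0$ proves \eqref{eq:commute}.

The function $(u-b_0)_+$ is the entropy for $G(p)=(p-p^*)_+$, and it is also a continuous function of $\phi(u)$. By \eqref{eq:commute} its variance vanishes. The same holds for $(a_0-u)_+$, and the last statement follows.
\end{proof}

\begin{lemma}[Rigidity of strict states]\label{lem:rigid}
Let $(k,\la)$ be a strict state and $\mu$ a probability measure on $I$. If $\av{\mu,\eta}\le\av{\nu[k,\la],\eta}$ for all entropies $\eta$, then $\mu=\nu[k,\la]$.
\end{lemma}

\begin{proof}
Both measures have the same mean since $\pm u$ are entropies. If $p_*<k<p^*$, take $G'(p)=(p-k)_+-c\,(k-p)_+$ and choose $c>0$ such that $\eta(\beta_-(k))=\eta(\beta_+(k))$. Then $\eta$ attains its minimum exactly at these two points. They therefore carry $\mu$, and the mean determines the weights. If $k\ge p^*$, strictness gives $\la=1$, and the entropy for $G'(p)=p-k$ has the unique minimizer $\beta_+(k)$. The case $k\le p_*$ is symmetric.
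\end{proof}

\subsection{Number of interfaces in the one-dimensional lattice}

For a single interface, the particles cross the spinodal interval one at a time \cite{HH18}. We replace this property by a count of sign changes of the kind used in the theory of total positivity. Call $s\in\{0,1\}^\Z$ \emph{compatible} with $u$ if $s_j=0$ whenever $u_j\le a$ and $s_j=1$ whenever $u_j\ge b$. Let $S(u)$ be the supremum of $\sum_j|s_{j+1}-s_j|$ over all compatible $s$.

\begin{lemma}[No creation of interfaces]\label{lem:count}
In case (B) we have $S(u(t))\le S_0$ for all $t\ge0$. In particular, at most $S_0$ particles lie in $(a,b)$, and $\la_\eps(t,\cdot):=1_{\{u_\eps(t,\cdot)\ge b\}}$ has at most $S_0$ jumps.
\end{lemma}

\begin{proof}
Clearly $S(u(0))\le S_0$. For fixed $\eps$ there is $\tau>0$ such that no particle moves by more than $\min\{a-a_0,b_0-b\}$ within time $\tau$. It suffices to prove $S(u(t))\le S(u(t_0))$ when $t_0\le t\le t_0+\tau$ and $S(u(t_0))<\infty$.

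Let $s$ be compatible with $u(t)$, and call a site \emph{wrong} if $s$ is incompatible with $u(t_0)$ there. Consider a wrong site $j$ with $u_j(t_0)\le a$. Then $s_j=1$ and $u_j(t)>a$. As long as both neighbors are at most $b_0$, we have
\[
\eps^2\dot u_j\le2\big(p^*-\phi(u_j)\big)\le C|u_j-a|,
\]
so $u_j$ cannot exceed $a$ by Gronwall's lemma. Hence some neighbor $n$ exceeds $b_0$ at some time, and $u_n\ge b$ holds throughout $[t_0,t]$. By symmetry, every wrong site $j$ has a neighbor $n$ which is not wrong and satisfies $s_n=s_j$.

The bonds $\{j,n\}$ are distinct and join different phases at time $t_0$, so there are only finitely many wrong sites. We flip them one by one. Each flip creates a jump on $\{j,n\}$ and removes at most one other jump. The resulting sequence is compatible with $u(t_0)$ and has at least as many jumps as $s$.

Finally, choosing $s_j=1-s_{j-1}$ from left to right on any finite set of spinodal sites shows that their number is at most $S$.
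\end{proof}

%------------------------------------------------------------------
\section{Analysis of the spinodal mass}\label{sec:spinodal}
%------------------------------------------------------------------

Throughout this section $\phi$ is rounded.

\begin{notation}[Cubes and local masses]
Cubes are half-open and parallel to the axes, and $\ell(Q)$ is the side length of $Q$. Trisection produces $3^d$ children, of which $Q^\circ$ is the middle one, and repeated trisection produces the \emph{triadic} subcubes. We write $f_Q$ for the mean of $f$ over $Q$, so that Poincar\'e's inequality reads
\begin{equation}\label{eq:poincare}
\big((f-f_Q)^2\big)_Q\le e_f(Q):=\ell(Q)^{2-d}\int_Q|\nabla f|^2 .
\end{equation}
By shifting and scaling a fixed function we obtain smooth weights $\psi_Q$, supported in $Q^\circ$, with $\int\psi_Q=1$ and $0\le\psi_Q\le C_1/|Q|$. For $\cI=[s,t]$ with $\ell(Q)^2<s\le t$ we set
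\[
\sigma^\pm_\cI(Q):=\int_{s-\ell(Q)^2}^t\int_Q(z^\pm)^2\dd x\dd t' .
\]
This quantity increases with $Q$ and $\cI$. If the sign and $\cI$ are fixed, we simply write $z$ and $\sigma$. We call $Q$ \emph{$D$-doubling} if $0<\sigma(Q)\le D\,\sigma(Q^\circ)$.
\end{notation}

\subsection{Local estimates for the excess functions}

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
There is a constant $C_0$, independent of $Q$ and $\cI$, such that
\[
\int_{Q^\circ}z(t')^2+\int_{s-\ell^2/9}^t\int_{Q^\circ}|\nabla z|^2\le C_0\,\ell^{-2}\sigma(Q),\qquad \ell=\ell(Q),
\]
holds for all $t'\in\cT\cap[s-\ell^2/9,t]$.
\end{lemma}

\begin{proof}
By symmetry we consider $z=z^+$. Take $G(p)=\frac12(p-p^*)_+^2$ and $\eta(b_0)=0$. Since $\phi$ is bi-Lipschitz on $[b_0,\max I]$, the function $\eta$ is comparable to $G\circ\phi$ on $I$. With $z_\eps:=(p_\eps-p^*)_+$ we have $\cD_\eps^G\ge\frac12\int|\nabla_\eps z_\eps|^2\dd J$. Hence \eqref{eq:balance}, \eqref{eq:weakgrad} and Proposition \ref{pro:young} give
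\[
\partial_t\av\eta+|\nabla z|^2\le\tfrac12\Delta z^2,\qquad C^{-1}z^2\le\av\eta\le Cz^2 .
\]
We test with the product of a spatial cutoff between $Q^\circ$ and $Q$ and a temporal cutoff that rises from $0$ at $s-\ell^2$ to $1$ at $s-\ell^2/9$.
\end{proof}

\begin{lemma}[Doubling cubes contain plateaus]\label{lem:plateau}
For $D>1$ and $0<\gamma\le1/4$ there is an integer $L\ge1$ with the following property. If $Q$ is $D$-doubling with side $\ell$, then there is a set of times in $(s-\ell^2,t)$, of measure at least $\ell^2/(2C_0D)$, at each of which some triadic $H\subset Q$ with $\ell(H)=3^{-L}\ell$ satisfies
\[
z_H>0,\qquad e_z(H)\le2\gamma\,z_H^2,\qquad |H\cap\{z=0\}|\le2\gamma|H| .
\]
\end{lemma}

\begin{proof}
Call a time in $(s-\ell^2/9,t)$ good if $\ell^2\int_{Q^\circ}|\nabla z|^2<2C_0D\int_{Q^\circ}z^2$. By Lemma \ref{lem:cacc}, the other times contribute at most $\sigma(Q)/(2D)$ to $\sigma(Q^\circ)$. The good times thus contribute at least $\sigma(Q)/(2D)$. Since $\int_{Q^\circ}z^2\le C_0\ell^{-2}\sigma(Q)$, their measure is at least $\ell^2/(2C_0D)$.

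Choose $L$ with $2C_0D\,9^{-L}\le\gamma$. At a good time, the defining inequality also holds with the integrals taken over one of the subcubes $H\subset Q^\circ$ of side $3^{-L}\ell$. This gives $e_z(H)<\gamma(z^2)_H$. By \eqref{eq:poincare} we infer $(z^2)_H<2z_H^2$ and hence the first two claims. The third follows from the second and \eqref{eq:poincare}.
\end{proof}

\subsection{Flatness estimates}

The next result is the second mechanism from the introduction. Its proof, in which each cube loses either mass or Hausdorff content, is modeled on Bourgain's bound for the dimension of harmonic measure \cite{Bou87}.

\begin{proposition}[Flatness near a persistent zero set]\label{pro:flat}
For $N\ge1$ and $0<\theta<1$ there is $\alpha\in(0,1)$, depending only on $N$, $\theta$, $d$ and $C_0$, with the following property. Let $Q_0$ be a cube of side $r$, let $\cI=[s,t]$ with $r^2<s$, and let $\cA$ be a family of triadic subcubes of $Q_0$ with common side $\rho$. Suppose that
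\begin{equation}\label{eq:zeroset}
|q\cap\{z(t')=0\}|\ge\theta|q|\qquad\text{for all $q\in\cA$ and a.e.\ } t'\in(s-r^2,t).
\end{equation}
Then the cubes $q\in\cA$ with $\sigma(q)>\rho^N$ have total volume at most $2|Q_0|\big(\rho\,r^{-N-1}\sigma(Q_0)\big)^\alpha$.
\end{proposition}

\begin{proof}
\step{Constants} Set
\[
M:=N+1,\qquad D:=3^{M3^d+1},\qquad c_\theta:=\tfrac19\big(\theta^{-1/2}+3^{d/2}\big)^{-2},\qquad\gamma:=c_\theta/4,
\]
and take $L$ from Lemma \ref{lem:plateau}. Choose $0<\alpha\le1/M$ so small that
\begin{equation}\label{eq:alpha}
3^{M\alpha}\big(1-3^{-d}+3^{-d}D^{-\alpha}\big)\le1,\qquad 3^{LM\alpha}\big(1-\tfrac12\,3^{-Ld}\big)\le1 .
\end{equation}
The first condition can be met because its left side equals $1$ at $\alpha=0$ and has derivative $-3^{-d}\ln3$ there. Define $\Psi(Q):=|Q|\big(\ell(Q)^{-M}\sigma(Q)\big)^\alpha$. Since $\sigma$ is monotone, we have
\begin{equation}\label{eq:psi}
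\Psi(R)\le\big(\ell(R)/\ell(Q)\big)^{d-M\alpha}\,\Psi(Q)\qquad\text{for } R\subset Q .
\end{equation}
Let $Q\subset Q_0$ be triadic with $\ell(Q)\ge3^L\rho$. We claim that the members of $\cA$ inside $Q$ can be covered by disjoint, proper triadic subcubes $Q_i$ of side at least $\rho$ with $\sum_i\Psi(Q_i)\le\Psi(Q)$.

\step{Non-doubling cubes} If $Q$ is not $D$-doubling, then $\sigma(Q^\circ)\le\sigma(Q)/D$. We cover by the children of $Q$ and use the first condition in \eqref{eq:alpha}.

\step{Doubling cubes} Otherwise we take a plateau $H$ from Lemma \ref{lem:plateau} at a time at which \eqref{eq:zeroset} holds. Then $f:=z/z_H$ satisfies $f_H=1$ and $e_f(H)\le2\gamma$. Let $q\in\cA$ be contained in $H$. By \eqref{eq:poincare} we have $\theta f_q^2\le e_f(q)$, and $|f_{R'}-f_R|^2\le3^de_f(R)$ whenever $R'$ is a child of $R$. Summing along the triadic chain from $q$ to $H$ gives
\[
1\le\big(\theta^{-1/2}+3^{d/2}\big)\sum_{q\subseteq R\subseteq H}e_f(R)^{1/2}.
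\]
Since $\sum_{n\ge0}3^{-n/2}<3$, some $R$ in this chain satisfies $e_f(R)\ge c_\theta\,\ell(R)/\ell(H)$. Let $R_i$ be the maximal triadic subcubes of $H$ that have this property and side at least $\rho$. They are disjoint, they cover the members of $\cA$ inside $H$, and
\[
\sum_i\Big(\frac{\ell(R_i)}{\ell(H)}\Big)^{d-M\alpha}\le\sum_i\Big(\frac{\ell(R_i)}{\ell(H)}\Big)^{d-1}\le\frac{\ell(H)^{2-d}}{c_\theta}\sum_i\int_{R_i}|\nabla f|^2\le\frac{2\gamma}{c_\theta}=\frac12 .
\]
We cover by the $R_i$ together with the $3^{Ld}-1$ triadic cubes of side $\ell(H)$ in $Q\setminus H$. The claim follows from \eqref{eq:psi} and the second condition in \eqref{eq:alpha}.

\step{Conclusion} Starting from $Q_0$, we apply the claim until all cubes have side less than $3^L\rho$. For such a cube $Q$, \eqref{eq:psi} and \eqref{eq:alpha} give $\sum_{q\subset Q}\Psi(q)\le3^{LM\alpha}\Psi(Q)\le2\Psi(Q)$. Hence $\sum_{q\in\cA}\Psi(q)\le2\Psi(Q_0)$. This proves the assertion because $\sigma(q)>\rho^N$ implies $\Psi(q)>\rho^{-\alpha}|q|$.
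\end{proof}

For the third mechanism we study the product $\sigma^+\sigma^-$, as is familiar for subsolutions with disjoint supports from \cite{ACF84}. Let $Q_r(x)$ be the cube with center $x$ and side $r$.

\begin{proposition}[One excess function is always flat]\label{pro:alt}
For a.e.\ $x\in\R^d$, all $0<t_0<T$ and all $N\ge1$ we have
\[
\sup_{t_0\le t\le T}\ \min_\pm\,\sigma^\pm_{[t,t]}\big(Q_r(x)\big)=O(r^N)\qquad\text{as } r\to0 .
\]
\end{proposition}

\begin{proof}
\step{Cost of simultaneous doubling} Let $D>1$ and $\cI=[t,t]$. We claim that there is $\cE_0>0$, independent of $t$ and $Q$, such that
\[
\cE(t,Q):=\ell(Q)^{-d}\int_{t-\ell(Q)^2}^t\int_Q|\nabla P|^2\ge\cE_0
\]
whenever $Q$ is $D$-doubling for both $z^+$ and $z^-$. All estimates involved are invariant under parabolic scaling, so we take $\ell(Q)=1$. Fix $b<b_1<b_2<b_0$ and $\gamma\le1/4$ with $b_0-2\gamma C_1|I|\ge b_2$.

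Lemma \ref{lem:plateau} for $z^+$ provides a time $t_1\in\cT\cap(t-1,t)$ and a cube $H\subset Q$ of side $3^{-L}$ such that $U(t_1)>b_0$ holds on $H$ outside a set of measure $2\gamma|H|$. Hence
\[
\int U(t_1)\,\psi_H\ge b_2 .
\]
Lemma \ref{lem:plateau} for $z^-$ provides a set of times of measure at least $1/(2C_0D)$ at which $(P-p_*)_+$ vanishes on a subset of $Q$ of measure at least $3^{-Ld}/2$. Among them we choose $t_2\in\cT$ with $\int_Q|\nabla P(t_2)|^2\le C\cE$. Then \eqref{eq:poincare} yields $\int_Q(P(t_2)-p_*)_+^2\le C\cE$. We have $u\le b_1+C(\phi(u)-p_*)_+$ on $I$, and $\av{(\phi-p_*)_+}=(P-p_*)_+$ by Proposition \ref{pro:young}. Hence
\[
\int U(t_2)\,\psi_H\le b_1+C\cE^{1/2}.
\]
Since $\partial_tU=\Delta P$, the two averages differ by at most $C\cE^{1/2}$. Thus $b_2-b_1\le C\cE^{1/2}$, which is the claim.

\step{Smallness of the energy} Almost every $x$ is a Lebesgue point, with finite value, of all functions $\int_{s_1}^{s_2}|\nabla P|^2\dd t$ with rational $0\le s_1<s_2$. For such $x$ we cover $[t_0,T]$ by finitely many open rational intervals on each of which $\int|\nabla P(t,x)|^2\dd t<\cE_0$. For small $r$, every interval $(t-r^2,t)$ with $t\in[t_0,T]$ lies in one of them. Hence there is $r_0>0$ with $\cE(t,Q_r(x))<\cE_0$ for all $r\le r_0$ and $t\in[t_0,T]$.

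\step{Iteration} For these $r$ and $t$, the cube $Q_r(x)$ fails to be $D$-doubling for at least one sign. The product $\Pi(r):=\sigma^+(Q_r(x))\,\sigma^-(Q_r(x))$ therefore satisfies $\Pi(r/3)\le\Pi(r)/D$. It remains to choose $D=3^{2N}$.
\end{proof}

\subsection{Backward persistence of mixtures}

We now turn to the first mechanism, which is a quantitative form of Plotnikov's monotonicity of the phase weights \cite{Plo94}. Given a small $\rho>0$ we set
\[
\delta:=\rho^{3m/(m-1)},\qquad N_0:=d+2+\frac{6m}{m-1},\qquad\text{so that}\qquad \delta^{1-1/m}=\rho^3,\quad\rho^{N_0}=\rho^{d+2}\delta^2 .
\]
Let $\chi_\rho^+$ be the continuous function that rises affinely from $0$ to $1$ across the component of $\{\phi>p^*-\delta\}$ containing $a$ and is constant on either side. Similarly, let $\chi^-_\rho$ fall from $1$ to $0$ across the component of $\{\phi<p_*+\delta\}$ containing $b$. By \eqref{eq:rounded}, these components extend a distance comparable to $\delta^{1/m}$ to both sides of $a$ and $b$, respectively. For a cube $q$ of side $\rho$ we define
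\[
X^\pm_q(t):=\int\av{\chi_\rho^\pm}(t)\,\psi_q\dd x .
\]
Thus $X^+_q$ measures the material outside the $-$-phase, and $X_q^-$ the material outside the $+$-phase. By Proposition \ref{pro:young}, $\av{\chi^\mp_\rho}$ vanishes where $z^\pm>0$. Therefore
\begin{equation}\label{eq:Xzero}
|q\cap\{z^\pm(t)=0\}|\ge C_1^{-1}X_q^\mp(t)\,|q|\qquad\text{for } t\in\cT .
\end{equation}

\begin{lemma}[Flatness implies monotonicity]\label{lem:mono}
Let $q$ have sufficiently small side $\rho$ and fix a sign. If $\sigma^\pm_\cI(q)\le\rho^{N_0}$, then
\[
X_q^\pm(t_2)\le X_q^\pm(t_1)+C\rho^3+C\rho\,(t_2-t_1)\qquad\text{for all } t_1<t_2\text{ in }\cT\cap\cI .
\]
\end{lemma}

\begin{proof}
We consider the sign $+$. Let $h$ be the length of the interval on which $\chi_\rho^+$ rises. The functions
\[
G(p)=h^{-1}(p-p^*+\delta)_+,\qquad \eta(u)=\chi^+_\rho(u)+h^{-1}\big(u-\beta_+(p^*-\delta)\big)_+
\]
form an entropy pair. Since $\phi'\ge c$ to the right of $b_0-c$, we have $0\le\eta-\chi_\rho^+\le C\,G\circ\phi$ on $I$. By Lemma \ref{lem:cacc} and the Cauchy--Schwarz inequality, the mean of $z^+$ over $q^\circ$ is at most $C\delta$ at all times in $\cT\cap\cI$. The mean of $\av{G\circ\phi}\le(\delta+z^+)/h$ over $q^\circ$ is thus at most $C\delta/h\le C\rho^3$. The claim follows from \eqref{eq:mv} with $\psi=\psi_q$ because $|\Delta\psi_q|\le C\rho^{-d-2}$.
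\end{proof}

The numbers $\chi^+_\rho(a)$ and $\chi^-_\rho(b)$ stay in a compact subset of $(0,1)$. From now on, $\rho\to0$ runs through a fixed sequence of powers of $1/3$ along which both converge. Then $\chi^\pm_\rho\to\chi^\pm$ pointwise, where $\chi^+=1_{(a,\infty)}$ except at $a$ and $\chi^-=1_{(-\infty,b)}$ except at $b$, and
\begin{equation}\label{eq:chi}
\chi^++\chi^->1\quad\text{on }[a,b],\qquad\chi^++\chi^-=1\quad\text{elsewhere}.
\end{equation}
We set $X^\pm:=\av{\chi^\pm}$ and denote by $q(x)$ the cube of the grid $\rho\Z^d$ that contains $x$. The averaging operators $f\mapsto\int f\psi_{q(\cdot)}$ are uniformly bounded on $L^1$ and converge strongly to the identity. Hence
\begin{equation}\label{eq:Xconv}
X^\pm_{q(\cdot)}(t)\to X^\pm(t,\cdot)\qquad\text{in $L^1_\loc(\R^d)$ for every } t\in\cT .
\end{equation}

\begin{proposition}[Mixtures persist backward in time]\label{pro:back}
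Let $t_0<T$ belong to $\cT$. For a.e.\ $x$ with $X^+(T,x)>0$ and $X^-(T,x)>0$ we have
\[
X^+(T,x)\le X^+(t_0,x)\qquad\text{and}\qquad X^-(T,x)\le X^-(t_0,x).
\]
\end{proposition}

\begin{proof}
\step{Two scales} Fix a small $\theta>0$ and a unit cube $W$ of the integer grid. Take $\alpha$ from Proposition \ref{pro:flat} for the parameters $N_0$ and $\theta/C_1$. Given $\rho$, let $r$ be the power of $1/3$ with
\[
\rho^\kappa\le r<3\rho^\kappa,\qquad \kappa:=\frac{\alpha}{4+2\alpha(N_0+1)} .
\]
Choose times $t_0<t_1<\dots<t_n=T$ in $\cT$ with $t_i-t_{i-1}\le r^2$ and $n\le Cr^{-2}$. Set $\cI_i:=[t_{i-1},t_i]$ and $\cI_i':=[t_{i-1}-r^2,t_i]$. We call a triadic cube $Q\subset W$ of side $r$ \emph{regular} if
\begin{equation}\label{eq:regular}
\min_\pm\sigma^\pm_{\cI_i'}(Q)\le\rho^{N_0}\qquad\text{for all } i=1,\dots,n .
\end{equation}
For $x\in Q$ we have $\sigma^\pm_{\cI'_i}(Q)\le\sigma^\pm_{[t_i,t_i]}(Q_{2r}(x))$. Proposition \ref{pro:alt} with $N>N_0/\kappa$ thus shows that a.e.\ $x\in W$ lies in a regular cube for all sufficiently small $\rho$.

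\step{Surviving cubes} Let $\cA_n$ consist of the triadic cubes $q$ of side $\rho$ that lie in a regular cube and satisfy $X_q^\pm(T)\ge2\theta$ for both signs. Going backward, we define
\[
\cA_{i-1}:=\big\{q\in\cA_i:\ \sigma^+_{\cI_i}(q)\le\rho^{N_0}\ \text{ and }\ \sigma^-_{\cI_i}(q)\le\rho^{N_0}\big\}.
\]
On each $\cI_i$ or $\cI_i'$, the error in Lemma \ref{lem:mono} is at most $C\rho r^2$. Since $n\le Cr^{-2}$, we obtain
\begin{equation}\label{eq:survive}
X^\pm_q(t_i)\ge X^\pm_q(T)-C\rho\qquad\text{for $q\in\cA_i$ and both signs.}
\end{equation}

\step{Loss in one time step} Fix $i\ge1$ and a regular cube $Q$. By symmetry we may assume that the minimum in \eqref{eq:regular} is attained for the sign $-$. Then $\sigma^-_{\cI_i'}(q)\le\rho^{N_0}$ holds for \emph{every} $q\subset Q$. If in addition $q\in\cA_i$, then Lemma \ref{lem:mono} and \eqref{eq:survive} give, for small $\rho$,
\[
X_q^-(t)\ge2\theta-C\rho\ge\theta\qquad\text{for all } t\in\cT\cap\cI_i' .
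\]
By \eqref{eq:Xzero}, these cubes satisfy \eqref{eq:zeroset} for $z^+$ and $\cI_i$, with $\theta/C_1$ in place of $\theta$. They can leave the family only if $\sigma^+_{\cI_i}(q)>\rho^{N_0}$. By Proposition \ref{pro:flat}, the members of $\cA_i\setminus\cA_{i-1}$ inside $Q$ thus have total volume at most $C|Q|(\rho\,r^{-N_0-1})^\alpha$.

\step{Conclusion} Summing over $Q$ and $i$, we find that $\cA_n\setminus\cA_0$ has total volume at most
\[
C\rho^\alpha r^{-2-\alpha(N_0+1)}\le C\rho^{\alpha/2}.
\]
This is summable over $\rho$. By the Borel--Cantelli lemma, a.e.\ $x\in W$ satisfies $q(x)\notin\cA_n\setminus\cA_0$ for all small $\rho$. Along a subsequence, \eqref{eq:Xconv} holds a.e.\ for $t=t_0$ and $t=T$. For a.e.\ $x\in W$ with $\min_\pm X^\pm(T,x)>2\theta$ we therefore have $q(x)\in\cA_0$ eventually, and \eqref{eq:survive} with $i=0$ yields both inequalities. Since $\theta$ and $W$ were arbitrary, the proof is complete.
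\end{proof}

%------------------------------------------------------------------
\section{Justification of the hysteretic limit model}\label{sec:limit}
%------------------------------------------------------------------

\subsection{Compactness and reduction to two phases}

\begin{proposition}[Structure of the limit for rounded laws]\label{pro:compA}
In case (A) we have $\nu=\nu[P,\la]$ a.e., with a strict state $(P,\la)$ and $\la(t,x)\in\{0,1,\la_\ini(x)\}$. Moreover, $\nu_t\to\nu_0$ as $t\to0$ in $\cT$.
\end{proposition}

\begin{proof}
\step{Initial trace} Let $\bar\nu$ be a Young measure limit of $\nu_t$ along a sequence $t\to0$ in $\cT$. By \eqref{eq:mv} with $s=0$ and separability, a.e.\ $x$ satisfies $\av{\bar\nu_x,\eta}\le\av{\nu_{0,x},\eta}$ for all entropies. Lemma \ref{lem:rigid} gives $\bar\nu=\nu_0$. The functions $\chi^\pm$ are continuous outside $\{a,b\}$, and $\nu_0$ does not charge this set. Hence $X^+(t)\rightharpoonup\la_\ini$ and $X^-(t)\rightharpoonup1-\la_\ini$ weakly-$*$ in $L^\infty$.

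\step{Absence of spinodal mass} Fix $T\in\cT$. Where $X^+(T,x)=0$, the measure $\nu_{T,x}$ is carried by $(-\infty,a)$, and where $X^-(T,x)=0$ it is carried by $(b,\infty)$. On the remaining set we let $t_0\to0$ in Proposition \ref{pro:back} and obtain
\[
X^+(T,x)\le\la_\ini(x),\qquad X^-(T,x)\le1-\la_\ini(x)\qquad\text{a.e.}
\]
By \eqref{eq:chi}, both are equalities and $\nu_{T,x}([a,b])=0$. In all three cases, $\la:=\nu((b,\infty))$ takes one of the stated values.

\step{Concentration of $p_\eps$} Fix a point $(t,x)$ at which \eqref{eq:commute} holds and $\nu([a,b])=0$. Disintegrate $\nu=\int\nu^k\dd\pi(k)$ with respect to $k=\phi(u)$. For $\pi$-a.e.\ $k$, the measure $\nu^k$ is carried by $\phi^{-1}(k)\setminus[a,b]$ and thus represents a strict state. Moreover, \eqref{eq:commute} says that $\av{\nu^k,\eta}=\av{\nu,\eta}$ for $\pi$-a.e.\ $k$ and all entropies. Lemma \ref{lem:rigid} gives $\nu=\nu^k$ for any such $k$, and hence $\nu=\nu[P,\la]$.
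\end{proof}

A bounded sequence that generates a Dirac measure converges in $L^q_\loc$ for all $q<\infty$. This proves the convergence statements of case (A).

\begin{proposition}[Structure of the limit for finitely many interfaces]\label{pro:compB}
In case (B) we have $u_\eps\to U$ in $L^q_\loc$ and $U\notin(a,b)$ a.e. For a.e.\ $t$, the function $\la(t,\cdot):=1_{\{U(t,\cdot)\ge b\}}$ has at most $S_0$ jumps. Moreover, $\nu_t\to\nu_0$ as $t\to0$ in $\cT$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:count}, we have $u_\eps=(1-\la_\eps)\beta_-(p_\eps)+\la_\eps\beta_+(p_\eps)$ at each time outside a set of length $S_0\eps$, and $\la_\eps$ has at most $S_0$ jumps. The functions $\beta_\pm$ are uniformly continuous, so \eqref{eq:energy} gives $u_\eps(\cdot,\cdot+h)-u_\eps\to0$ in $L^1_\loc$ as $(h,\eps)\to0$. The spatial mollifications of $u_\eps$ converge strongly by the proof of Proposition \ref{pro:young}. Hence $u_\eps\to U$ strongly. It follows that $U\notin(a,b)$ and $\la_\eps\to\la$, and the bound on the jumps passes to the limit.

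Similarly, $\la_\eps(0)$ is precompact in $L^1_\loc$, so $\la_\ini\in\{0,1\}$ and $\nu_0=\delta_{U_\ini}$ for some function $U_\ini$. Let $\bar\nu$ be a limit of $\nu_t$ along a sequence $t\to0$ in $\cT$. Where $U_\ini\notin\{a,b\}$, Lemma \ref{lem:rigid} gives $\bar\nu=\nu_0$ as before. Since $\la(t)$ converges a.e.\ along a subsequence, $\bar\nu_x$ is carried by one of the intervals $(-\infty,a]$ and $[b,\infty)$. Its mean is $U_\ini(x)$, so $\bar\nu_x=\nu_{0,x}$ holds also where $U_\ini(x)\in\{a,b\}$.
\end{proof}

\subsection{Passage to the limit}

\begin{theorem}[Every limit is a hysteretic solution]\label{thm:limit}
In both cases (A) and (B), the pair $(P,\la)$ satisfies all conditions of Definition \ref{def:sol}.
\end{theorem}

\begin{proof}
The equation and the initial condition have been established above.

\step{Entropy inequalities} For smooth $G$, Taylor's formula gives $\cD^G_\eps=\frac12\int g_\eps|\nabla_\eps p_\eps|^2\dd J$, where $g_\eps\ge0$ is an average of $G''$ between $p_\eps$ and $\hat p_\eps$. Since $p_\eps\to P$ strongly and $\hat p_\eps-p_\eps=\eps\nabla_\eps p_\eps$, the functions $g_\eps$ converge boundedly and locally in measure to $G''(P)$. By \eqref{eq:weakgrad} we get $g_\eps^{1/2}\nabla_\eps p_\eps\rightharpoonup G''(P)^{1/2}\,y\cdot\nabla P$. Weak lower semicontinuity in \eqref{eq:balance} yields \eqref{eq:entropy}.

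\step{Reduction of the flow rule} Fix rational numbers $0<s_0<t_0$, and let $E$ be the set of all $x$ such that $z^+(\cdot,x)=0$ a.e.\ on $(s_0,t_0)$. By Fubini's theorem and symmetry it suffices to prove, for all $s<t$ in $\cT\cap(s_0,t_0)$, that
\begin{equation}\label{eq:relay}
\la(t,x)\le\la(s,x)\qquad\text{for a.e.\ }x\in E .
\end{equation}

\step{Case (A)} Fix a power $r$ of $1/3$ with $r^2<s-s_0$ and a cube $Q_0$ of the grid $r\Z^d$. We apply Proposition \ref{pro:flat} to $z^+$, with $\cI=[s,t]$, $N=N_0$, $\theta=1/2$, and the family of triadic cubes $q$ of side $\rho$ with $|q\cap E|\ge|q|/2$. The exceptional volume is $O(\rho^\alpha)$. By Lebesgue's density theorem and the Borel--Cantelli lemma, a.e.\ $x\in E\cap Q_0$ satisfies $\sigma^+_\cI(q(x))\le\rho^{N_0}$ for all small $\rho$. Since $X^+=\la$, Lemma \ref{lem:mono} and \eqref{eq:Xconv} imply \eqref{eq:relay}.

\step{Case (B)} The function $w:=\int_s^tz^+\dd t'$ lies in $H^1_\loc(\R)$, is thus continuous, and vanishes a.e.\ on $E$. Up to a null set, $\{\la(s)=0,\ \la(t)=1\}$ is a finite union of open intervals. It suffices to show that $w$ has at most one zero in each of them.

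On such an interval, \eqref{eq:mv} with $\eta=(u-b_0)_+$ gives $w''\ge0$. If there were two zeros $x_1<x_2$, then $w\ge0$ would vanish between them, and so $P\le p^*$ on $(s,t)\times(x_1,x_2)$. We use a logarithmic entropy in the manner of Moser \cite{Mos64}. For $\delta>0$, let $G$ be smooth and convex with $G'(p)=(p^*+\delta-p)^{-1}$ for $p\le p^*$, so that $G''=(G')^2$ there and $\eta$ is increasing. Testing \eqref{eq:entropy} with $\psi^2$, where $0\ne\psi\in C_c^\infty(x_1,x_2)$, gives
\[
\int_a^b\frac{\mathrm{d}u}{p^*+\delta-\phi(u)}\int\psi^2\le\int_s^t\!\!\int\Big(-2\psi\psi'G'(P)P_x-\psi^2G'(P)^2P_x^2\Big)\le(t-s)\int(\psi')^2 .
\]
Since $p^*-\phi(u)\le C(u-a)$ on $[a,b]$, the left side diverges as $\delta\to0$. This is a contradiction.
\end{proof}

\subsection{Uniqueness for affine stable branches}

We finally suppose that $d=1$, $\phi(u)=u+1$ for $u\le a$, and $\phi(u)=u-1$ for $u\ge b$. We call a hysteretic solution \emph{sharp} if $\la\in\{0,1\}$ and the number of jumps of $\la(t,\cdot)$ is essentially bounded. For such solutions $U=P+2\la-1$, and hence
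\[
\cH P=-2\la_t,\qquad\text{where }\ \cH:=\partial_t-\partial_x^2 .
\]
We first derive entropy inequalities that no longer involve the spinodal branch.

\begin{lemma}[Renormalized entropy inequalities]\label{lem:renorm}
Every sharp solution satisfies
\begin{equation}\label{eq:renorm}
\partial_t\big(G(P)+2c\la\big)+G''(P)P_x^2\le\partial_x^2G(P)
\end{equation}
for all smooth convex $G$ and all $c\in[G'(p_*),G'(p^*)]$.
\end{lemma}

\begin{proof}
\step{Time increments} For $\tau>0$ let $V:=P(\cdot+\tau,\cdot)-P$. We claim that
\begin{equation}\label{eq:time}
\|V\|^2_{L^2(K)}=o(\tau)\qquad\text{for compact }K\subset(0,\infty)\times\R .
\end{equation}
Let $S$ bound the number of jumps. For a.e.\ $t$, each interval $Q$ of length $r$ contains an interval $H$ of length $r/(2S+1)$ on which $\la(t)$ and $\la(t+\tau)$ are constant. On $H$, the increment $U(t+\tau)-U(t)$ either equals $V(t)$, or it has a fixed sign and modulus at least $b-a$. Since $V$ is bounded, both cases give
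\[
\Big|\int V(t)\,\psi_H\Big|\le C\Big|\int\big(U(t+\tau)-U(t)\big)\psi_H\Big|\le Cr^{-2}\int_t^{t+\tau}\!\!\int_Q|P_x| .
\]
The Poincar\'e and Cauchy--Schwarz inequalities now yield
\[
\int_QV(t)^2\le Cr^2\int_QV_x(t)^2+C\tau r^{-2}\int_t^{t+\tau}\!\!\int_QP_x^2 .
\]
We take $r^2=M\tau$, sum over a partition into intervals $Q$, and integrate in $t$. Since $V_x\to0$ in $L^2_\loc$, we obtain $\limsup_{\tau\to0}\tau^{-1}\|V\|_{L^2(K)}^2\le C/M$. Letting $M\to\infty$ proves \eqref{eq:time}.

\step{Commutator} We argue in the spirit of \cite{DL89}. Let $\omega\ge0$ be a mollifier on $\R^2$, and let a superscript $r$ denote convolution with $r^{-3}\omega(t/r^2,x/r)$. With $Z:=P(t-r^2s,x-ry)-P(t,x)$ we have
\[
\cH\big(G(P)^r\big)-G'(P)\,\cH P^r=\iint\frac{G(P+Z)-G(P)-G'(P)Z}{r^2}\,(\cH\omega)(s,y)\dd s\dd y .
\]
By \eqref{eq:time}, $Z/r\to-yP_x$ in $L^2_\loc$, uniformly for bounded $(s,y)$. Since $\iint\frac12y^2\,\cH\omega=-1$, the right side tends to $-G''(P)P_x^2$ in $L^1_\loc$. For $\cR_G:=\cH G(P)+G''(P)P_x^2$ this means
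\begin{equation}\label{eq:comm}
(\cR_G)^r=-2G'(P)\la^r_t+o(1)\qquad\text{in }L^1_\loc .
\end{equation}

\step{Sign of $\la_t^r$} Up to a constant we have $\eta(U)=G(P)+c_G\la$ with $c_G:=\int_{a_0}^bG'(\phi(u))\dd u$. Thus \eqref{eq:entropy} reads $\cR_G+c_G\la_t\le0$, and \eqref{eq:comm} gives
\[
\big(c_G-2G'(P)\big)\la_t^r\le o(1).
\]
Let $p_*<k<p^*$. If $G'$ vanishes exactly on $(-\infty,k]$, then $c_G>0$. If it vanishes exactly on $[k,\infty)$, then $c_G<0$. These two choices show that
\begin{equation}\label{eq:signs}
(\la^r_t)_+\,1_{\{P\le k\}}\to0,\qquad(-\la_t^r)_+\,1_{\{P\ge k\}}\to0\qquad\text{in }L^1_\loc .
\end{equation}
Now let $G'(p_*)<c<G'(p^*)$ and choose $k\in(p_*,p^*)$ with $G'(k)=c$. By \eqref{eq:comm} and \eqref{eq:signs},
\[
(\cR_G+2c\la_t)^r=2\big(G'(k)-G'(P)\big)\la_t^r+o(1)\le o(1),
\]
which proves \eqref{eq:renorm}. The remaining values of $c$ are reached by adding a small multiple of $(2p-p_*-p^*)^2$ to $G$ and passing to the limit.
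\end{proof}

The distance in the next theorem is that of Hilpert \cite{Hil89}, which is also used in \cite{HH13}. As we have little regularity in time, we double the variables and treat the two critical levels as in Carrillo's work \cite{Car99}.

\begin{theorem}[Stability and uniqueness]\label{thm:unique}
Any two sharp solutions $(P,\la)$ and $(\tilde P,\tilde\la)$ satisfy, for a.e.\ $t>0$,
\[
\int\frac{|P-\tilde P|(t)+2|\la-\tilde\la|(t)}{\cosh x}\dd x\le \mathrm{e}^{t}\int\frac{|P_\ini-\tilde P_\ini|+2|\la_\ini-\tilde\la_\ini|}{\cosh x}\dd x .
\]
\end{theorem}

\begin{proof}
We evaluate $(P,\la)$ at $(t,x)$ and $(\tilde P,\tilde\la)$ at $(s,y)$, and set
\[
F:=(P-\tilde P)_+,\qquad E:=F+2\la(1-\tilde\la).
\]
Let $G_\delta$ be smooth and convex with $G_\delta(p)=p_+$ for $|p|\ge\delta$ and $G_\delta''\le C/\delta$. Let $\Sigma_\delta$ be the open $\delta$-neighborhood of $\{p_*,p^*\}$, and let $\zeta(t,x,s,y)\ge0$ be a test function supported in $\{t,s>0\}$. In the next two steps, $\int$ refers to all four variables.

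\step{Inequalities for each solution} Fix $(s,y)$. If $\tilde P\notin\Sigma_\delta$, then \eqref{eq:renorm} applies with $G=G_\delta(\cdot-\tilde P)$ and $c=1-\tilde\la$. Indeed, $\tilde\la=0$ implies $\tilde P\le p^*-\delta$ and so $G'(p^*)=1$, while $\tilde\la=1$ implies $\tilde P\ge p_*+\delta$ and so $G'(p_*)=0$. If $\tilde P\in\Sigma_\delta$, the same $c$ is admissible after shifting $G$ by $\pm\delta$, and we drop the dissipation. Integration over $(s,y)$ gives
\[
\int E\zeta_t+F\zeta_{xx}\ge\int1_{\{\tilde P\notin\Sigma_\delta\}}\,G_\delta''(P-\tilde P)\,P_x^2\,\zeta-C\delta .
\]
The same argument for the second solution, with $G=G_\delta(P-\cdot)$ and $c=-\la$, yields
\[
\int E\zeta_s+F\zeta_{yy}\ge\int1_{\{P\notin\Sigma_\delta\}}\,G_\delta''(P-\tilde P)\,\tilde P_y^2\,\zeta-C\delta .
\]

\step{Mixed term} Integration by parts gives
\[
2\int F\zeta_{xy}\ge-2\int G_\delta''(P-\tilde P)\,P_x\tilde P_y\,\zeta-C\delta .
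\]
We add the three inequalities. Where $P,\tilde P\notin\Sigma_\delta$, the integrands on the right sum to $G_\delta''\,(P_x-\tilde P_y)^2\zeta\ge0$. Elsewhere the mixed term vanishes unless $P,\tilde P\in\Sigma_{2\delta}$. Its contribution is therefore at most
\begin{equation}\label{eq:mixed}
\frac C\delta\,\big\|P_x1_{\{P\in\Sigma_{2\delta}\}}\big\|_{L^1(K)}\,\big\|\tilde P_y1_{\{\tilde P\in\Sigma_{2\delta}\}}\big\|_{L^1(K)}
\end{equation}
for some compact $K$. Using \eqref{eq:renorm} with $|G'|\le C$ and $G''\ge1/\delta$ on $\Sigma_{2\delta}$, we find $\|P_x1_{\{P\in\Sigma_{2\delta}\}}\|^2_{L^2(K)}\le C\delta$. Moreover, $P_x=0$ a.e.\ where $P\in\{p_*,p^*\}$, and the rest of $K\cap\{P\in\Sigma_{2\delta}\}$ has measure tending to zero. By the Cauchy--Schwarz inequality, each norm in \eqref{eq:mixed} is $o(\delta^{1/2})$. Letting $\delta\to0$ we arrive at
\[
\int E\,(\partial_t+\partial_s)\zeta+F\,(\partial_x+\partial_y)^2\zeta\ge0 .
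\]

\step{Conclusion} Concentrating $\zeta$ on the diagonal $(s,y)=(t,x)$ gives $\partial_tE\le\partial_x^2F$. The weight $w=1/\cosh x$ satisfies $w''\le w$, and $0\le F\le E$. Hence $\frac{\mathrm d}{\mathrm dt}\int Ew\dd x\le\int Ew\dd x$. The initial condition and the bound on the jumps imply that both solutions attain their data in $L^1_\loc$. We apply Gronwall's lemma and add the estimate with the two solutions exchanged.
\end{proof}

By Proposition \ref{pro:compB} and Theorem \ref{thm:limit}, every limit in case (B) is a sharp solution with data $(P_\ini,\la_\ini)$. For the laws considered in this subsection, all these limits coincide by Theorem \ref{thm:unique}, so the entire family converges. This completes the proof of Main result \ref{res:main}.

\end{document}
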